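\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,times,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\TT{\mathbb T}
\newcommand\Po{\mathrm{Po}}
\newcommand\Var{\mathrm{Var}}
\newcommand\Cov{\mathrm{Cov}}
\newcommand\eps{\varepsilon}
\newcommand\cI{\mathcal I}
\newcommand\cN{\mathcal N}
\newcommand\fm{\mathfrak m}
\newcommand\dcol{d_{\mathrm{col}}}
\newcommand\dcond{d_{\mathrm{cond}}}
\newcommand\ann{\phi_{\mathrm{ann}}}

\begin{document}

\title{The number of solutions in random hypergraph 2-colouring\\ beyond the condensation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

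\begin{abstract}
For every $k\ge3$ and every density below the colourability threshold, we prove a central limit theorem for the logarithm of the number of 2-colourings of the random $k$-uniform hypergraph. The limiting variance on the scale $\sqrt n$ is positive if and only if the density exceeds the condensation threshold. The limiting distribution was previously known only below condensation, where the fluctuations are bounded. We also show that the condensation threshold is strictly smaller than the colourability threshold for every $k\ge3$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Once a random constraint satisfaction problem is known to have solutions, one would like to know how much their number varies between instances. We study this question for $H_k(n,m)$, the uniformly random $k$-uniform hypergraph on $[n]=\{1,\dots,n\}$ with $m$ distinct edges, where $k\ge3$ is fixed. A \emph{2-colouring} is a map $[n]\to\{\pm1\}$ under which no edge is monochromatic, and $Z(H)$ is the number of 2-colourings of $H$. We let $n\to\infty$ with $km/n\to d>0$.

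Two values of the density $d$ matter. The \emph{colourability threshold} $\dcol$ is the supremum of the densities at which $Z>0$ with high probability (w.h.p.). Zakharov \cite{Zak} recently proved that $Z=0$ w.h.p.\ for $d>\dcol$. The \emph{condensation threshold} $\dcond$ is the largest number such that at all smaller densities $n^{-1}\ln Z$ converges in probability to the first moment prediction
$$\ann(d)=\ln2+\frac dk\,g_*,\qquad g_*=\ln(1-2^{1-k}).$$

Rassmann \cite{Ras} proved that for $d/k\le2^{k-1}\ln2-2$ the difference $\ln Z-\ln\E Z$ converges in distribution, and that the limit is determined by the numbers of short cycles. Coja-Oghlan, Kapetanopoulos and M\"uller \cite{CKM} extended this to all $d<\dcond$ and all $k\ge3$. Both proofs compare $Z$ with its expectation. For $d>\dcond$ this is impossible, because $Z$ is then exponentially smaller than $\E Z$. In that regime a few large clusters of solutions are predicted to dominate, and distant vertices are predicted to be correlated \cite{KMRSZ}. To our knowledge no limit law for $\ln Z$ was known there for any $k$.

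\subsection{Results}
Our main result covers the entire colourable phase.

\begin{theorem}\label{T:main}
Let $k\ge3$. Then $0<\dcond<\dcol<\infty$. For every $d\in(0,\dcol)$ there is $\varsigma(d)\in[0,\infty)$ such that, if $km/n\to d$ and $Z=Z(H_k(n,m))$, then
$$\frac{\ln Z-\E[\ln Z\mid Z>0]}{\sqrt n}\ \longrightarrow\ N\big(0,\varsigma(d)^2\big)\qquad\text{in distribution.}$$
Moreover, $\varsigma(d)=0$ for $d\le\dcond$ and $\varsigma(d)>0$ for $\dcond<d<\dcol$.
\end{theorem}

In particular, the bounded fluctuations found in \cite{CKM,Ras} end exactly at condensation.

\begin{corollary}\label{C:anti}
Let $k\ge3$ and $km/n\to d\in(\dcond,\dcol)$. For all sequences $a_n$ and $\omega_n=o(\sqrt n)$ we have $\pr[|\ln Z(H_k(n,m))-a_n|\le\omega_n]\to0$.
\end{corollary}

The proof also describes the exponential order of $Z$.

\begin{theorem}\label{T:phi}
Let $k\ge3$. There is a continuously differentiable function $\phi$ on $(0,\dcol)$ such that $n^{-1}\ln Z(H_k(n,m))\to\phi(d)$ in probability whenever $km/n\to d\in(0,\dcol)$. Furthermore, $\phi'(d)\to-\infty$ as $d\uparrow\dcol$.
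\end{theorem}

\begin{remark}
Formula \eqref{e:var} expresses $\varsigma(d)$ through a function on a Galton--Watson forest. This function is constructed as a limit, and we have no closed form for it. At the single density $d=\dcond$ we show that the fluctuations are $o(\sqrt n)$, but we do not determine their order. We also do not claim that the centring in Theorem~\ref{T:main} can be replaced by $n\phi(km/n)$.
\end{remark}

\subsection{Discussion and further related work}
For large $k$, the inequality $\dcond<\dcol$ is due to Coja-Oghlan and Zdeborov\'a \cite{CZ}. For random \emph{regular} NAE-SAT with large $k$, the condensation regime was analysed by Sly, Sun and Zhang \cite{SSZ} and by Nam, Sly and Sohn \cite{NSS}. Concentration of $n^{-1}\ln Z$ in random satisfiability problems was studied by Abbe and Montanari \cite{AM}.

The existence of the $k$-SAT threshold was proved by Carenini \cite{Car}, and a second proof was given by OpenAI \cite{OAI1}. The M\'ezard--Parisi formula for diluted spin glasses was established in \cite{OAI2,Pan2}. Panchenko \cite{Pan3}, adapting an argument of OpenAI, showed that vanishing ground state energy implies satisfiability at smaller densities. We use none of these results. Our argument gives a different proof of the existence of the threshold for hypergraph 2-colouring, first shown in \cite{Zak}.

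The closest central limit theorem is the one for random 2-SAT by Chatterjee et al.\ \cite{CCM}. Following Chen, Dey and Panchenko \cite{CDP}, they express the variance through two correlated instances, and so do we. Their proof rests on Gibbs uniqueness, which is not available here. We replace it by three steps.

First, we show that the local statistics of a \emph{single} random assignment are exponentially concentrated, at every density and temperature. We use the interpolation method \cite{BGT,FL,GT} to prove concavity in the proportions of small components, much as Salez \cite{Sal} proved concavity in the degree distribution. We then play this concavity against convexity in an external field, an idea familiar from the differentiability of the Parisi formula \cite{Pan1}.

Second, long paths transmit arbitrarily weak interactions. By analytic continuation, the local statistics therefore determine the distribution of the joint marginals of several random vertices. They do so even under a biased law of the hypergraph, provided that the bias is insensitive to small modifications. This proviso is a form of stochastic stability \cite{AC}.

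Third, we choose two different biases. One yields moment bounds for the effect of a single edge, which is what allows us to treat hard constraints. The other shows that only the local part of this effect contributes to the fluctuations.

\subsection{Preliminaries and notation}\label{S:pre}
Hypergraphs may have multiple edges. For $\beta\in(0,\infty)$ and $\sigma:V(H)\to\{\pm1\}$ let
$$w_\beta(H,\sigma)=e^{-\beta\,\#\{\text{monochromatic edges}\}},\quad Z_\beta(H)=\sum_\sigma w_\beta(H,\sigma),\quad F_\beta=\ln Z_\beta,\quad \mu_{H,\beta}(\sigma)=\frac{w_\beta(H,\sigma)}{Z_\beta(H)}.$$
A \emph{pinning} $\pi$ prescribes the colours of $|\pi|$ vertices, and $\mu^\pi_{H,\beta}$ is the corresponding conditional measure. For a measure $\nu$ we write $\nu(f)=\int f\,d\nu$.

In the Poisson model $G(n,d)$ the $k$-subsets of $[n]$ have independent $\Po(\lambda)$ multiplicities, where $\lambda=d/\binom{n-1}{k-1}$. Unless stated otherwise, $n\to\infty$ along an arbitrary sequence of integers, $d_n\to d\in(0,\infty)$ is arbitrary, $G=G(n,d_n)$, and $M$ is the number of edges of $G$. Because the sequences are arbitrary, our estimates hold uniformly over them, and a limit that does not depend on the sequence $d_n$ is continuous in $d$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-K})$ for every $K$. For instance, the maximum degree of $G$ is at most $\ln^2n$ w.o.p.

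A function $Y$ of hypergraphs is \emph{invariant} if it is unchanged by relabelling the vertices. Put $\nabla_eY(H)=Y(H+e)-Y(H)$, $e_0=[k]$, $\nabla=\nabla_{e_0}$ and
$$\cI(Y)=\lambda\sum_e\E(\nabla_eY(G))^2.$$
Obtain $G^s$ from $G$ by keeping each edge with probability $s$ and adding an independent copy of $G(n,(1-s)d_n)$. Let $P_sY(G)=\E[Y(G^s)\mid G]$. We use the following standard facts \cite[Chapters 4, 18--20]{LP} for functions that grow at most polynomially in $M$.

\begin{fact}\label{F:poi}
\begin{enumerate}
\item $\E\sum_{e\in G}f(G,e)=\lambda\sum_e\E f(G+e,e)$. For invariant $Y$ we have $\frac{\partial}{\partial d}\E Y(G(n,d))=\frac nk\E\nabla Y(G(n,d))$.
\item For every family $\mathcal A$ of $k$-sets, $\E\Var(Y\mid\text{edges outside }\mathcal A)\le\lambda\sum_{e\in\mathcal A}\E(\nabla_eY)^2$.
\item $\Cov(Y,Y')=\lambda\sum_e\int_0^1\E[\nabla_eY\cdot P_s\nabla_eY']\,ds$.
\item There is an orthogonal decomposition $Y=\sum_{j\ge0}Y_j$ with $P_sY=\sum s^jY_j$ and $\cI(Y)=\sum j\,\E Y_j^2$. In particular $P_s$ is self-adjoint and positive, $P_s^2=P_{s^2}$, and $\cI(P_sY)\le\max_j(js^{2j})\,\E Y^2$.
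\end{enumerate}
\end{fact}

Azuma's inequality given $M$, together with the Chernoff bound for $M$, yields the next fact.

\begin{fact}\label{F:conc}
If $\sup_{e,H}|\nabla_eY(H)|=O(n^{1/3})$, then for every $\eps>0$ we have $|Y(G)-\E Y(G)|\le\eps n$ w.o.p.
\end{fact}

Finally, consider a random forest with roots $1,\dots,k$ in which every vertex spawns independently $\Po(sd)$ common edges, $\Po((1-s)d)$ edges of a first kind and $\Po((1-s)d)$ edges of a second kind. Each edge brings $k-1$ new vertices. Let $\TT$ be the part reached from the roots through common edges and edges of the first kind, and define $\TT^s$ likewise with the second kind. Both are Galton--Watson forests with $\Po(d)$ offspring edges. A \emph{local function} $u$ is a bounded function of the isomorphism type of a bounded-radius neighbourhood of $k$ roots. In $G$ the roots are $1,\dots,k$ unless specified. The usual first and second moment computation shows that the neighbourhood of the roots in $G$ converges in total variation to that in $\TT$, and that
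\begin{equation}\label{e:lln}
\text{the average of }u(G,x)u(G^s,x)\text{ over all root tuples $x$ converges in probability to }\E[u(\TT)u(\TT^s)].
\end{equation}

\section{Outline of the proof}

We work with soft constraints and let $\beta$ grow with $n$. The starting point is a standard consequence of interpolation (cf.\ \cite{BGT}), which we reprove in Section~\ref{S:local}.

\begin{proposition}\label{P:limit}
For all $\beta,d\in(0,\infty)$ the limit $\phi_\beta(d)=\lim n^{-1}\E F_\beta(G)$ exists and depends only on $\beta$ and $d$.
\end{proposition}

The function $\phi_\beta(d)$ is continuous in $d$ and non-increasing in both arguments. Put
$$\phi(d)=\inf_\beta\phi_\beta(d),\qquad d^*=\sup\{d:\phi(d)>-\infty\}.$$
For $d<1/(k-1)$ all but $o(n)$ edges lie in tree components w.h.p., and so $\phi(d)=\ann(d)$. In particular $d^*>0$.

For an unpinned vertex $v$ we measure how close it is to being frozen by
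$$X_v=X_v(H,\pi)=-\ln\min_{s=\pm1}\mu^\pi_{H,\beta}(\sigma_v=s)\le\ln2+\beta\deg v.$$
Call $d$ \emph{tame} if there are $C,\beta_0$ such that for every sequence $d_n\to d$ and every fixed $r$,
$$\limsup_{n\to\infty}\ \max\big\{\E X_v(G,\pi)^5:\ \beta_0\le\beta\le2n^{1/3},\ |\pi|\le r,\ v\text{ unpinned}\big\}\le C.$$
The following proposition, proved in Section~\ref{S:mom}, is the heart of the argument.

\begin{proposition}\label{P:tame}
\begin{enumerate}
\item Every $d\in(0,d^*)$ is tame.
\item If $d^*<\infty$, then $\liminf_n\E[-\nabla F_{n^{1/3}}(G(n,d))]\to\infty$ as $d\uparrow d^*$.
\end{enumerate}
\end{proposition}

To see what tameness gives, let $\fm$ be the maximum of $\E X_v(G,\pi)^5$ over $|\pi|\le1$, at a given $\beta$. Since $1\ge e^{\nabla F_\beta}\ge\mu_{G,\beta}(\sigma_1=1,\sigma_2=-1)$, we have $\E|\nabla F_\beta|^5\le32\fm$. The expected number of monochromatic edges under $\mu_{G,\beta}$ equals $-\partial_\beta\E F_\beta$. By Fact~\ref{F:poi}(1),
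\begin{equation}\label{e:viol}
-\partial_\beta\E F_\beta(G)\le\frac{d_nn}k\,\E\min\{1,e^{-\beta-\nabla F_\beta}\}\le\frac{d_nn}k\Big(e^{-\beta/2}+\pr[|\nabla F_\beta|>\beta/2]\Big)\le c\,d_nn(1+\fm)\beta^{-5}
\end{equation}
with an absolute constant $c$.

\begin{lemma}\label{L:soft}
Let $d$ be tame, $\beta_n\to\infty$ and $\beta_n\le2n^{1/3}$. Then $\E|\nabla F_{\beta_n}|^5=O(1)$ and $n^{-1}\E F_{\beta_n}(G)\to\phi(d)\ge0$. For $\beta=n^{1/3}$ we have $\pr[Z(G)<Z_\beta(G)/2]=O(n^{-2/3})$.
\end{lemma}
\begin{proof}
The first claim was just shown. Integrating \eqref{e:viol} gives $0\le\E F_{\beta'}-\E F_{\beta_n}=O(n\beta'^{-4})$ for every large fixed $\beta'$. Hence $\phi(d)$ is finite and is the limit of $n^{-1}\E F_{\beta_n}$. Next, $1-Z/Z_\beta$ is the $\mu_{G,\beta}$-probability that some edge is monochromatic. So the last claim follows from \eqref{e:viol} and Markov's inequality. It implies that $Z_\beta\ge Z\ge1$ w.h.p., whence $\phi(d)\ge0$ by Fact~\ref{F:conc}.
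\end{proof}

In Section~\ref{S:clt} we prove a central limit theorem for the soft model.

\begin{proposition}\label{P:clt}
Let $d$ be tame. There is a square integrable function $g=g_d$ of $\TT$, with mean $\bar g=\bar g(d)$, such that the following holds for $F=F_{\beta_n}$ whenever $\beta_n\to\infty$ and $\beta_n\le n^{1/3}$.
\begin{enumerate}
\item $\E[u(G)\nabla F(G)]\to\E[u(\TT)g(\TT)]$ for every local function $u$.
\item The pair $n^{-1/2}\big(F-\E F-\bar g(M-\E M),\ M-\E M\big)$ converges in distribution to two independent centred normal variables with variances $\varsigma(d)^2$ and $d/k$, where
\begin{equation}\label{e:var}
\varsigma(d)^2=\frac dk\int_0^1\Cov\big(g(\TT),g(\TT^s)\big)\,ds.
\end{equation}
\item $\varsigma(d)=0$ if and only if $g$ is almost surely constant.
\end{enumerate}
\end{proposition}

We now derive the results of the introduction. The first task is to decide when the variance vanishes.

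\begin{lemma}\label{L:var}
On $(0,d^*)$ the function $\phi$ is continuously differentiable with $k\phi'=\bar g\le g_*$. Moreover, $\varsigma(d)=0$ if and only if $\phi(d)=\ann(d)$.
\end{lemma}
\begin{proof}
The functions $f_n(d)=n^{-1}\E F_{n^{1/3}}(G(n,d))$ converge to $\phi$. By Fact~\ref{F:poi}(1) and Proposition~\ref{P:clt}(1), $kf_n'(d_n)\to\bar g(d)$ whenever $d_n\to d$. So $kf_n'\to\bar g$ locally uniformly, $\bar g$ is continuous, and $k\phi'=\bar g$.

Under any assignment a fraction of at least $2^{1-k}-o(1)$ of all $k$-sets is monochromatic. By symmetry $\E e^{\nabla F-g_*}\le1+o(1)$, and therefore
\begin{equation}\label{e:jensen}
0\le\E\big[e^{\nabla F-g_*}-1-(\nabla F-g_*)\big]\le g_*-\bar g+o(1).
\end{equation}
Thus $\bar g\le g_*$, and $\ann-\phi$ is non-decreasing and non-negative. If it vanishes at $d$, then so does its derivative, that is, $\bar g=g_*$. Then \eqref{e:jensen} shows that $\nabla F\to g_*$ in probability, and hence in $L^1$. By Proposition~\ref{P:clt} we get $g=g_*$ a.s.\ and $\varsigma(d)=0$.

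Conversely, suppose that $\varsigma(d)=0$, so that $g$ is constant. If all roots are isolated then $\nabla F=g_*+o(1)$, so the constant is $g_*$. We compute $\phi(d)$ by adding vertices one at a time, as in \cite{ASS}. Take $N<n\le2N$, $F=F_{N^{1/3}}$ and $G=G(n,d)$. Let $a_j=\E[F(G)\mid\deg1=j]$. By symmetry $a_{j+1}-a_j=\E[\nabla F\mid\deg1=j]$. The function $\omega(j)=\pr[\Po(d)>j]/\pr[\Po(d)=j]$ is bounded by $e^d$, so Proposition~\ref{P:clt}(1) gives
$$\E F(G)-a_0=\E[\omega(\deg1)\nabla F]=dg_*+o(1).$$
Moreover, $a_0=\ln2+\E F(G(n-1,d'))$ with $d'=d(n-k)/(n-1)$. By Fact~\ref{F:poi}(1),
$$\E F(G(n-1,d))-\E F(G(n-1,d'))=\frac{d(k-1)}kg_*+o(1).$$
Hence $\E F(G(n,d))-\E F(G(n-1,d))=\ann(d)+o(1)$, uniformly in $n$. Summing over $N<n\le2N$ and using Lemma~\ref{L:soft} yields $\phi(d)=\ann(d)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:phi}]
Let $d<d^*$, $d_n=km/n$, $F=F_{n^{1/3}}$ and $F^0=\ln\max\{Z,1\}$. We have $\E F=O(n)$, $0\le F^0\le n$, and $\Var F=O(n)$ by Fact~\ref{F:poi}(2). Also $|F-F^0|\le\ln2$ outside an event of probability $O(n^{-2/3})$. Thus $\E|F-F^0|=O(n^{1/3})$. So Proposition~\ref{P:clt}(2) holds with $F^0-\E F$ in place of $F-\E F$, and $(F^0-\E F)/\sqrt n$ is uniformly integrable.

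We pass to $H=H_k(n,m)$ by monotonicity, as in \cite{Jan}. The hypergraph $G$ has no multiple edges w.h.p. Given this and $M=m'$, it is distributed as $H_k(n,m')$. For $\eps>0$ let $\mathcal E^\pm$ be the event that $G$ has no multiple edges and $0\le\pm(M-m)\le\eps\sqrt n$. Both events have probability bounded away from zero. Since adding edges cannot increase $Z$, the law of $Z(H)$ lies stochastically between the laws of $Z(G)$ given $\mathcal E^+$ and given $\mathcal E^-$.

Under either conditioning, $(F^0-\E F)/\sqrt n$ converges in distribution, with convergence of means, to the sum of an $N(0,\varsigma^2)$ variable and a variable bounded by $|\bar g|\eps$. Letting $\eps\to0$ shows that $(F^0(H)-\E F)/\sqrt n\to N(0,\varsigma^2)$ and that $\E F^0(H)=\E F+o(\sqrt n)$. Moreover, $\pr[Z(H)=0]\le\pr[Z(G)=0\mid\mathcal E^+]=O(n^{-2/3})$, so $\E[\ln Z(H)\mid Z(H)>0]=\E F^0(H)+O(n^{1/3})$. This proves the central limit theorem for $d<d^*$, and also that $n^{-1}\ln Z(H)\to\phi(d)$.

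As $0\le\phi\le\ann$ on $(0,d^*)$, we have $d^*<\infty$. If $d>d'>d^*$, then $\phi_\beta(d')<0$ for some $\beta$. By Fact~\ref{F:conc}, $Z\le Z_\beta<1$ w.h.p.\ in $G(n,d')$, and by monotonicity $Z(H)=0$ w.h.p. Hence $d^*=\dcol$.

Proposition~\ref{P:tame}(2) and Lemma~\ref{L:var} show that $\phi'(d)\to-\infty$ as $d\uparrow\dcol$. So the continuous non-decreasing function $\ann-\phi$ vanishes for small $d$ and is positive near $\dcol$. Its zero set is therefore $(0,\dcond]$ with $0<\dcond<\dcol$, and Lemma~\ref{L:var} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:anti}]
The limit in Theorem~\ref{T:main} has a continuous distribution function, so the convergence of distribution functions is uniform.
\end{proof}

\section{Local statistics of a random assignment}\label{S:local}

\subsection{Gadgets}
A \emph{gadget} $T$ is a finite $k$-uniform hyperforest whose vertices are divided into $i$ \emph{inner vertices} and $r$ ordered \emph{terminals}. We require that every terminal has degree one and that every edge contains an inner vertex. A \emph{copy} of $T$ in $H$ is an injection $V(T)\to V(H)$ such that the edges of $H$ meeting the images of the inner vertices are, with multiplicity, exactly the images of the edges of $T$. Let $N_T(H)$ be the number of copies. For $\tau\in\{\pm1\}^r$ let $N_{T,\tau}(H,\sigma)$ be the number of copies whose terminals have the colours $\tau$ under $\sigma$. If $T$ has $\kappa$ components, then
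$$\E N_T(G)\sim c_Tn^\kappa,\qquad c_T=((k-1)!\,d)^{|E(T)|}e^{-di}.$$

A copy of a connected gadget can be explored starting from any of its inner vertices. Hence there is a constant $K_T$ such that each vertex is an inner vertex of at most $K_T$ copies. In particular, adding an edge creates or destroys at most $2kK_T$ copies, and a vertex $v$ belongs to at most $K_T(1+k\deg v)$ copies. Tuples of vertex-disjoint copies of the components of a general gadget $T$ are precisely the copies of $T$. With Fact~\ref{F:conc} this shows that for every $\eps>0$, w.o.p.,
\begin{equation}\label{e:copies}
|N_T(G)-c_Tn^\kappa|\le\eps n^\kappa,\qquad\text{and every vertex lies in $O(n^{\kappa-1}\ln^2n)$ copies of $T$.}
\end{equation}

The aim of this section is the following statement. It is essential that $\eta$ does not depend on $\beta$.

\begin{proposition}\label{P:local}
For every $T$ and $\tau$ there are numbers $p_{T,\tau}(d,\beta)\in[0,1]$, continuous in $d$, with the following property. For every compact $J\subset(0,\infty)$ and $\zeta>0$ there is $\eta>0$ such that for all $d\in J$ and $\beta\in(0,\infty)$, w.o.p.
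$$\sum_\sigma w_\beta(G,\sigma)\mathbf 1\big\{|N_{T,\tau}(G,\sigma)-p_{T,\tau}(d,\beta)N_T(G)|>\zeta N_T(G)\big\}\le\exp\big(n(\phi_\beta(d)-2\eta)\big).$$
\end{proposition}

\subsection{Interpolation}
Fix $\alpha,\beta\in(0,\infty)$. A \emph{piece} $c$ is a finite connected hypergraph together with a set of distinguished vertices, called \emph{ports}, and a real function $h_c$ of the colours of its vertices. Its size is $\|c\|=|V(c)|+|E(c)|+\max|h_c|$. A \emph{base} $B$ is a finite disjoint union of pieces, and $\|B\|$ is the sum of their sizes. If $B$ has $N$ ports, let $B^+$ arise by adding $\Po(\alpha N)$ edges, each an independent uniform $k$-tuple of ports, with repetitions allowed. Put
$$\Psi(B)=\E\ln\sum_\sigma w_\beta(B^+,\sigma)\exp\Big(\sum_ch_c(\sigma)\Big).$$
A \emph{profile} is a family $x=(x_c)$ of non-negative numbers, indexed by isomorphism types of pieces, with $\|x\|=\sum x_c\|c\|<\infty$. Let $\#_c(B)$ count the pieces of type $c$. Random bases $B_n$ \emph{have profile} $x$ if $\E\sum_c|\#_c(B_n)-nx_c|\,\|c\|=o(n)$.

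\begin{lemma}\label{L:int}
There is a function $\Psi_*$ on profiles such that $\E\Psi(B_n)/n\to\Psi_*(x)$ whenever $B_n$ has profile $x$, and $\Psi_*(\frac{x+y}2)\ge\frac12(\Psi_*(x)+\Psi_*(y))$ for all $x,y$.
\end{lemma}
\begin{proof}
We claim that
\begin{equation}\label{e:super}
\Psi(B_1\sqcup B_2)\ge\Psi(B_1)+\Psi(B_2),\qquad|\Psi(B_1\sqcup B_2)-\Psi(B_1)|\le C_{\alpha,\beta}\|B_2\|.
\end{equation}
Let $B_j$ have $N_j$ ports and put $N=N_1+N_2$. The second inequality holds because the added edges can be coupled so that on average at most $2\alpha kN_2$ of them differ.

For the first, we may assume $N_1,N_2>0$. At time $t\in[0,1]$ add $\Po(t\alpha N)$ tuples from all ports and $\Po((1-t)\alpha N_j)$ tuples from the ports of $B_j$, for $j=1,2$. Draw $\ell$ independent samples from the resulting Gibbs measure. Let $\rho_\tau$ and $\rho_{j,\tau}$ be the fractions of all ports, and of the ports of $B_j$, whose colours in these samples form the vector $\tau\in\{\pm1\}^\ell$. Expanding $\ln(1-(1-e^{-\beta})y)$ in powers of $y$, we find that the expected log-partition function has $t$-derivative
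$$\alpha\sum_{\ell\ge1}\frac{(1-e^{-\beta})^\ell}{\ell}\,\E\sum_\tau\big(N_1\rho_{1,\tau}^k+N_2\rho_{2,\tau}^k-N\rho_\tau^k\big).$$
This is non-negative by the convexity of $y\mapsto y^k$ on $[0,1]$, which proves \eqref{e:super}.

Let $B(n,x)$ consist of $\lfloor nx_c\rfloor$ pieces of each type $c$. The base $B(n',x)$ contains $\lfloor n'/n\rfloor$ disjoint copies of $B(n,x)$. So \eqref{e:super} gives
$$\liminf_{n'\to\infty}\frac{\Psi(B(n',x))}{n'}\ge\frac{\Psi(B(n,x))}n-C_{\alpha,\beta}\Big(\|x\|-\frac{\|B(n,x)\|}n\Big).$$
The last bracket tends to zero, so $\Psi(B(n,x))/n$ has a limit $\Psi_*(x)$. The second part of \eqref{e:super} extends this to all bases with profile $x$. The first part, applied to $B(n,x)\sqcup B(n,y)$, gives the inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:limit}]
Let $B_n$ consist of $n$ isolated ports with $h_c=0$, and take $\alpha=d/k$. Then $B_n^+$ and $G$ can be coupled to differ in $o(n)$ edges on average. Now apply Lemma~\ref{L:int}.
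\end{proof}

Concavity also bounds the average effect of an edge, uniformly in $\beta$.

\begin{lemma}\label{L:slope}
For every $d\in(0,d^*)$ there is $A$ such that for every $\beta\in(0,\infty)$ some sequence $d_n\to d$ satisfies $\limsup\E[-\nabla F_\beta(G(n,d_n))]\le A$.
\end{lemma}
\begin{proof}
Take $\alpha=d/k$. Consider bases on $n$ vertices, all of them ports, with $h_c=0$, that consist of $\lfloor yn\rfloor$ disjoint edges and isolated vertices. Let $f(y)$ be the corresponding value of $\Psi_*$. Then $f$ is Lipschitz and midpoint concave, hence concave, and $f(0)=\phi_\beta(d)\le\ln2$.

Write $G(n,d+\delta)$ as the union of $G(n,d)$ and an independent $G(n,\delta)$. The latter has $(y(\delta)+o(1))n$ isolated edges w.h.p., where $y(\delta)=\delta e^{-k\delta}/k$, and on average at most $(\delta^2+o(1))n$ other edges. Hence
$$f(y(\delta))-\beta\delta^2\le\phi_\beta(d+\delta)\le f(y(\delta)).$$
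Fix $\delta_0\in(0,1/k)$ with $d+\delta_0<d^*$, and let $A=(\ln2-\phi(d+\delta_0))/y(\delta_0)$. By concavity $f(0)-f(y)\le Ay$ for $y\le y(\delta_0)$. So $\phi_\beta(d)-\phi_\beta(d+\delta)\le A\delta/k+\beta\delta^2$ for $\delta\le\delta_0$. By Fact~\ref{F:poi}(1) and the mean value theorem, for each $n$ some density in $[d,d+\delta]$ satisfies $\E[-\nabla F_\beta]\le A+k\beta\delta+o(1)$. Let $\delta\to0$ sufficiently slowly.
\end{proof}

\subsection{Proof of Proposition~\ref{P:local}}
Suppose first that $T$ is connected. Let $\hat d=1+\max J$ and define $q$ by $k\hat d\sqrt{kq}=1/2$. Let $U$ contain each vertex independently with probability $q$. Let $G_0$ be the hypergraph on $[n]$ formed by the edges of $G$ that meet $U$.

On a shortest path $e_1,\dots,e_j$ in $G_0$ the edges $e_1,e_3,\dots$ are pairwise disjoint, and each meets $U$. So the expected number of vertices in the component of a given vertex is at most $1+\sum_{j\ge1}(k\hat d)^j(kq)^{j/2}=2$. In other words,
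\begin{equation}\label{e:sub}
\E\sum_c|V(c)|^2\le2n,
\end{equation}
where $c$ ranges over the components of $G_0$.

A copy of $T$ whose inner vertices all lie in $U$ is contained in one component of $G_0$, and is determined by that component. Let $N_c(\sigma)$ be $q^{-i}$ times the number of such copies in $c$ with terminal colours $\tau$. Then $0\le N_c\le q^{-i}K_T|V(c)|$, and the average of $\sum_cN_c(\sigma)$ over $U$ is $N_{T,\tau}(G,\sigma)$.

For $s\in\mathbb R$, turn $G_0$ into a base with ports $[n]\setminus U$ and $h_c=sN_c$. The frequency of each type of component converges in probability, by the same moment computation as for \eqref{e:lln}. By \eqref{e:sub} and the Poisson tails of the degrees, large components contribute negligibly to the total size. So these bases have a profile $x^s$. Take $\alpha=(1-q)^{k-1}d/k$. Then the edges added in forming $B^+$ can be coupled with $G\setminus G_0$ up to $o(n)$ edges on average. Hence
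$$\chi(s):=\Psi_*(x^s)=\lim\frac1n\E\ln\sum_\sigma w_\beta(G,\sigma)\exp\Big(s\sum_cN_c(\sigma)\Big).$$
In particular $\chi$ is convex and $\chi(0)=\phi_\beta(d)$.

Now take $h_c=\pm sN_c$ instead, with independent uniform signs for the components. These bases have profile $(x^s+x^{-s})/2$. We average over the signs inside the logarithm, using Jensen's inequality, the bound $\cosh y\le e^{y^2/2}$ and \eqref{e:sub}. Together with Lemma~\ref{L:int} this gives
$$\chi(s)+\chi(-s)\le2\Psi_*\Big(\frac{x^s+x^{-s}}2\Big)\le2\chi(0)+Cs^2,\qquad C=2K_T^2q^{-2i}.$$
Let $a$ be a subgradient of $\chi$ at $0$. Since $\chi(-s)\ge\chi(0)-as$, we obtain $\chi(s)\le\phi_\beta(d)+as+Cs^2$ for all $s$. Here $C$ does not depend on $\beta$.

Let $Y_s=\ln\sum_\sigma w_\beta(G,\sigma)\exp(sN_{T,\tau}(G,\sigma))$. By Jensen's inequality for the average over $U$, we have $\limsup\E Y_s/n\le\chi(s)$. Fact~\ref{F:conc} applies to $Y_s$. Taking $s=\pm\zeta/(2C)$, we conclude that w.o.p.
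\begin{equation}\label{e:chern}
\sum_\sigma w_\beta(G,\sigma)\mathbf 1\{|N_{T,\tau}(G,\sigma)-an|>\zeta n\}\le\exp\big(n(\phi_\beta(d)-\zeta^2/(5C))\big).
\end{equation}
Set $p_{T,\tau}(d,\beta)=a/c_T$. As $c_T$ is bounded below on $J$, the asserted bound follows from \eqref{e:chern} and \eqref{e:copies}. Since $F_\beta(G)/n\to\phi_\beta(d)$ in probability, $p_{T,\tau}(d,\beta)$ is the limit in probability of $\mu_{G,\beta}(N_{T,\tau})/N_T$ for every sequence $d_n\to d$. Thus it lies in $[0,1]$, does not depend on $J$, and is continuous in $d$.

For general $T$, the numbers $N_T$ and $N_{T,\tau}$ are products over the components of $T$, up to an error that is $O(n^{\kappa-1}\ln^2n)$ w.o.p., uniformly in $\sigma$. So we may take for $p_{T,\tau}$ the product of the values for the components.\qed

\section{From local statistics to joint marginals}

A \emph{scheme at $d$} is a sequence $(n,d_n,\beta_n,\pi_n)$ with $n\to\infty$, $d_n\to d$, $\beta_n=O(n^{1/3})$ and pinnings of size $|\pi_n|\le\ln^5n$. It is \emph{$(\beta_0,\eta)$-regular} if $\beta_n\ge\beta_0$ for large $n$ and
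$$\liminf n^{-1}\E F_{\beta_n}(G)\ge\phi_{\beta_0}(d)-\eta.$$
We usually write $\beta,\pi$ for $\beta_n,\pi_n$. Choose distinct unpinned vertices $x_1,\dots,x_r$ of $G$ uniformly at random, and let $\nu$ be the law of their colours under $\mu^\pi_{G,\beta}$. So $\nu$ is a random point of the simplex $\mathcal P_r$ of probability measures on $\{\pm1\}^r$. For a gadget $T$, obtain $G\oplus T$ by identifying the terminals with $x_1,\dots,x_r$ and adding the inner vertices as new vertices $n+1,\dots,n+i$.

Let $\psi_{T,\beta}(\tau)$ be the total $w_\beta$-weight of the assignments of $T$ with terminal colours $\tau$. Let $\psi_T(\tau)$ be the number of 2-colourings among them. Then $0\le\psi_{T,\beta}-\psi_T\le2^ie^{-\beta}$. Call $T$ \emph{soft} if $\psi_T\ge1$ everywhere, and in this case define
$$\Phi_{T,\tau}:\mathcal P_r\to[0,1],\qquad\Phi_{T,\tau}(\nu)=\frac{\nu(\tau)\psi_T(\tau)}{\nu(\psi_T)}.$$
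A \emph{test function} is a finite linear combination $\Phi=\sum c_{T,\tau}\Phi_{T,\tau}$ over soft gadgets with $r$ terminals. We fix such a representation and put $\bar\Phi(d,\beta_0)=\sum c_{T,\tau}p_{T,\tau}(d,\beta_0)$, which is continuous in $d$.

\begin{proposition}\label{P:tilt}
Let $\Phi$ be a test function, $J\subset(0,\infty)$ compact and $\zeta>0$. There are $\eta,\beta_1,K>0$ such that the following holds for all $d\in J$, all $\beta_0\ge\beta_1$ and every $(\beta_0,\eta)$-regular scheme at $d$. Let $Y=Y_n$ be a function of hypergraphs on $n$ or more vertices, with $0\le Y\le n^{O(1)}$, that is unchanged by relabelling the unpinned vertices. Then
$$\big|\E\big[Y(G)\big(\Phi(\nu)-\bar\Phi(d,\beta_0)\big)\big]\big|\le\zeta\,\E Y(G)+K\max_T\E|Y(G\oplus T)-Y(G)|+o(1),$$
where $T$ ranges over the gadgets that occur in $\Phi$.
\end{proposition}
\begin{proof}
By linearity we may assume that $\Phi=\Phi_{T,\tau}$. Take $\eta$ from Proposition~\ref{P:local} with $\zeta/4$ in place of $\zeta$, and let $p=p_{T,\tau}(d,\beta_0)$. Let $G^+$ be the Poisson hypergraph on $[n+i]$ with the same $\lambda$ as $G$.

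Regularity and Fact~\ref{F:conc} show that $F_\beta(G^+)\ge n(\phi_{\beta_0}(d)-4\eta/3)$ w.o.p. Imposing $\pi$ lowers the log-partition function by at most $|\pi|(\ln2+\beta\ln^2n)=o(n)$ w.o.p. On the other hand $w_\beta\le w_{\beta_0}$. So Proposition~\ref{P:local}, applied at $\beta_0$, shows that w.o.p.\ the assignments with $|N_{T,\tau}-pN_T|>\zeta N_T/4$ have $\mu^\pi_{G^+,\beta}$-probability at most $e^{-\eta n/2}$. Let $N'_T$ and $N'_{T,\tau}$ count only the copies that avoid the pinned vertices. By \eqref{e:copies}, w.o.p.
\begin{equation}\label{e:typ}
|\mu^\pi_{G^+,\beta}(N'_{T,\tau})-pN'_T|\le\zeta N'_T/2.
\end{equation}

All injections of $V(T)$ into the unpinned vertices are equally likely to be copies. Given that one of them is a copy, $G^+$ with this copy is distributed as $G\oplus T$, up to relabelling the unpinned vertices. Multiply \eqref{e:typ} by $Y(G^+)$, take expectations and divide by $\E N'_T$. The exceptional event contributes $o(1)$ because $Y$ and $N'_T$ are polynomially bounded. We obtain
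$$\Big|\E\Big[Y(G\oplus T)\Big(\frac{\nu(\tau)\psi_{T,\beta}(\tau)}{\nu(\psi_{T,\beta})}-p\Big)\Big]\Big|\le\frac\zeta2\,\E Y(G\oplus T)+o(1).$$
Since $T$ is soft, the fraction is within $\zeta/2$ of $\Phi(\nu)$ once $\beta_1$ is large. Replacing $Y(G\oplus T)$ by $Y(G)$ on both sides gives the claim with $K=1+\zeta$.
\end{proof}

Test functions approximate all the functions that we need. The \emph{path} $L_\ell$ has a spine $u_0,\dots,u_\ell$ with terminals $u_0,u_\ell$. Its $j$th edge consists of $u_{j-1}$, $u_j$ and $k-2$ further vertices of degree one. Summing over these further vertices produces the weight
$$2^{k-2}-\mathbf 1\{\sigma_{u_{j-1}}=\sigma_{u_j}\}\ \propto\ 1+\theta\sigma_{u_{j-1}}\sigma_{u_j},\qquad\theta=-\frac1{2^{k-1}-1}.$$
Hence $\psi_{L_\ell}(\tau)\propto1+\theta^\ell\tau_1\tau_2$. As $0<|\theta|<1$, paths are soft. For $|z|\le1$ and $\psi:\{\pm1\}^r\to\mathbb R$ let
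$$Q_z\psi(\tau)=\sum_{\tau'}\psi(\tau')\prod_{j=1}^r\frac{1+z\tau_j\tau'_j}2.$$

\begin{lemma}\label{L:dense}
\begin{enumerate}
\item For every continuous $h:[0,1]\to\mathbb R$, the function $\nu\mapsto h(\nu(\tau_1\ne\tau_2))$ on $\mathcal P_2$ is a uniform limit of test functions that involve only the paths $L_\ell$ with $\ell\ge2$.
\item For every gadget $T$ and $z\in(0,1)$, the function $\nu\mapsto\ln\nu(Q_z\psi_T)$ is a uniform limit of test functions.
\end{enumerate}
\end{lemma}
\begin{proof}
For soft $T$ and any $f$, the function $\nu\mapsto\nu(f)/\nu(\psi_T)$ is a linear combination of the $\Phi_{T,\tau}$. In particular, constants are test functions.

(1) Write $y=\nu(\tau_1\tau_2)=1-2\nu(\tau_1\ne\tau_2)$. The path $L_\ell$ provides the function $1/(1+\theta^\ell y)$. Suppose that a finite signed measure $\varrho$ on $[-1,1]$ annihilates these functions for all $\ell\ge2$. Then $z\mapsto\int(1+zy)^{-1}d\varrho(y)$ is analytic on $(-1,1)$, and its zeros accumulate at $0$. So it vanishes identically, all moments of $\varrho$ vanish, and $\varrho=0$. The Hahn--Banach theorem gives the claim.

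(2) Hyperforests are 2-colourable, so $\psi_T\not\equiv0$ and $Q_z\psi_T>0$ for $|z|<1$. Extend $T$ by attaching a path $L_\ell$ to each terminal, with the far ends as the new terminals. The result is a soft gadget whose weight function is proportional to $Q_{\theta^\ell}\psi_T$. Let $\varrho$ be a finite signed measure on $\mathcal P_r$ that annihilates all test functions. For each $\tau$, the function
$$z\mapsto\int\frac{\nu(\tau)}{\nu(Q_z\psi_T)}\,d\varrho(\nu)$$
is real analytic on $(-1,1)$ and vanishes at every $\theta^\ell$. So it vanishes identically. Multiplying by $\partial_zQ_z\psi_T(\tau)$ and summing over $\tau$ shows that $\int\ln\nu(Q_z\psi_T)\,d\varrho(\nu)$ does not depend on $z$. At $z=0$ the integrand is constant, so the integral is zero. Again the Hahn--Banach theorem applies.
\end{proof}

\section{The moment calculation}\label{S:mom}

We derive Proposition~\ref{P:tame} from the following criterion.

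\begin{proposition}\label{P:crit}
Let $J\subset(0,\infty)$ be a compact interval and $A>0$. There are $\eta,\beta_1>0$ such that for every $\beta_0\ge\beta_1$ there is $\delta>0$ with the following property. Suppose that at $d_0\in J$ there is a $(\beta_0,\eta)$-regular scheme without pinned vertices along which $\limsup\E[-\nabla F_\beta]\le A$. Then every $d\in J$ with $|d-d_0|\le\delta$ is tame.
\end{proposition}

\subsection{Choice of the constants}
Let $\Delta$ be a $\Po(1+\max J)$ variable and put
$$C_0=2\,\E[(\Delta+1)^42^\Delta],\qquad\eps=\frac1{4C_0},\qquad\gamma=\frac{\eps^2}{70}.$$
Choose $t>\ln(4k)$ with $A/(t-\ln(4k))\le\gamma^{k-1}$. Let $h:[0,1]\to[0,1]$ be continuous, equal to $1$ on $[0,2e^{-t}]$ and equal to $0$ on $[4e^{-t},1]$. We abbreviate $h(\nu(\tau_1\ne\tau_2))$ to $h(\nu)$.

By Lemma~\ref{L:dense}(1) there is a test function $\Phi$, built from paths of length at least two, with $\sup|\Phi(\nu)-h(\nu)|\le\gamma$. Let $i$ bound the numbers of inner vertices of these paths. Take $\eta,\beta_1,K$ from Proposition~\ref{P:tilt} with $\zeta=\gamma$. Choose $L\ge i$ such that $(1+i/L)^5-1\le\gamma/K$, and set
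$$C_1=2(L+t)^5+1,\qquad C_2=2C_0(C_1+1)+3.$$
None of these constants depends on $\beta_0$. Increase $\beta_1$ so that $\beta_1\ge t$ and, with $c$ from \eqref{e:viol},
\begin{equation}\label{e:beta1}
c(1+\max J)(1+C_2)\beta_1^{-4}\le\eta/2.
\end{equation}
Finally, given $\beta_0\ge\beta_1$, choose $\delta$ such that $|\bar\Phi(d,\beta_0)-\bar\Phi(d',\beta_0)|\le\gamma$ for all $d,d'\in J$ with $|d-d'|\le\delta$. From now on let $d_0$ and $d$ be as in Proposition~\ref{P:crit}.

\begin{lemma}\label{L:Phi}
We have $\bar\Phi(d,\beta_0)\le4\gamma$.
\end{lemma}
\begin{proof}
Work along the given scheme at $d_0$. Let $\mathcal E$ be the event that $\mu_{G,\beta}(\sigma_1\ne\sigma_j)\le4e^{-t}$ for $j=2,\dots,k$. By symmetry and Jensen's inequality, $\pr[\mathcal E]\ge(\E h(\nu))^{k-1}-o(1)$. On $\mathcal E$ we have $e^{\nabla F_\beta}\le e^{-\beta}+4(k-1)e^{-t}\le4ke^{-t}$. Since $-\nabla F_\beta\ge0$, Markov's inequality gives $\limsup\pr[\mathcal E]\le\gamma^{k-1}$. Hence $\limsup\E h(\nu)\le\gamma$. Proposition~\ref{P:tilt} with $Y=1$ yields $\bar\Phi(d_0,\beta_0)\le3\gamma$, and the choice of $\delta$ does the rest.
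\end{proof}

\subsection{Many frozen vertices}
Let $\Theta(H,\pi)$ be the $\lceil\eps n\rceil$-th largest of the values $X_v(H,\pi)$ over the unpinned vertices $v$. We bound its fifth moment by biasing the hypergraph with $\Theta$ itself.

\begin{lemma}\label{L:Theta}
Along every $(\beta_0,\eta)$-regular scheme at $d$ we have $\E\Theta(G,\pi)^5\le C_1$ for large $n$.
\end{lemma}
\begin{proof}
Let $T$ be one of the paths in $\Phi$. Attaching $T$ reweights the assignments of $G$ by $\psi_{T,\beta}\in[1,2^i]$. So $X_v$ changes by at most $i$ for each old vertex $v$.

Whatever the colours of the terminals, each inner vertex of $T$ takes either colour in some 2-colouring of $T$. Indeed, every assignment of the spine extends to a 2-colouring. Also, as the length is at least two, the two spine vertices of any given edge can be coloured differently, which leaves the other vertices of that edge free. Thus $X_v\le i$ for the new vertices. Keeping the rank $\lceil\eps n\rceil$ in the definition of $\Theta$, we conclude that $|\Theta(G\oplus T,\pi)-\Theta(G,\pi)|\le i$.

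Consequently $Y=(L+\min\{\Theta,n\})^5$ satisfies $|Y(G\oplus T)-Y(G)|\le\gamma Y(G)/K$. Proposition~\ref{P:tilt} and Lemma~\ref{L:Phi} give
$$\E[Y(G)h(\nu)]\le(\bar\Phi(d,\beta_0)+3\gamma)\E Y(G)+o(1)\le7\gamma\,\E Y(G)+o(1).$$
If $\Theta\ge t$, then there are a colour and at least $\eps n/2$ unpinned vertices each of which takes this colour with probability at most $e^{-t}$. If $x_1,x_2$ are two of them, then $h(\nu)=1$. Thus $\E[h(\nu)\mid G]\ge\eps^2/5=14\gamma$ on $\{\Theta\ge t\}$. It follows that $\E[Y\mathbf 1\{\Theta\ge t\}]\le\frac12\E Y+o(1)$, and therefore $\E Y\le2(L+t)^5+o(1)$. Finally, $\Theta\le\ln2+\beta kM/(\eps n)$, so the event $\{\Theta>n\}$ contributes $o(1)$ to $\E\Theta^5$.
\end{proof}

\subsection{Few frozen vertices}
Fix a sequence $d_n\to d$. Let $\beta_n^*$ be the largest $\beta\in[\beta_0,2n^{1/3}]$ with $\E F_\beta(G)\ge\E F_{\beta_0}(G)-\eta n$. Put $\Lambda=\lceil\ln^2n\rceil$.

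\begin{lemma}\label{L:rec}
For large $n$ we have $\E X_v(G,\pi)^5\le C_2$ for all $\beta\in[\beta_0,\beta_n^*]$, all $|\pi|\le\Lambda$ and all unpinned $v$.
\end{lemma}
\begin{proof}
For $0\le j\le\Lambda$ let $G_j$ be the hypergraph induced by $G$ on $[n-j]$. It is a Poisson hypergraph of density $d+o(1)$, and $\E F_\beta(G_j)=\E F_\beta(G)+o(n)$. So every choice of $j\le\Lambda$, of $\beta\in[\beta_0,\beta^*_n]$ and of a pinning of size at most $2\Lambda^2$ yields a regular scheme. Hence Lemma~\ref{L:Theta} holds uniformly over these choices. Fix $\beta$ and let
$$\fm_j=\max\{\E X_v(G_j,\pi)^5:\ |\pi|\le(j+1)\Lambda,\ v\text{ unpinned}\}.$$
We bound $\fm_j$ in terms of $\fm_{j+1}$ for $j<\Lambda$.

Given a pinning $\pi'$ of $G_{j+1}$ and distinct vertices $a,b$, let $\xi(\pi',a,b)=\beta$ if both are pinned. Otherwise let $\xi(\pi',a,b)$ be the smallest value of $X_w(G_{j+1},\pi')$ over the unpinned $w\in\{a,b\}$. Let $\pi'$ be fixed with $|\pi'|\le(j+2)\Lambda$, and let $(a,b)$ be uniformly random. If neither vertex is pinned, then $\xi^5\le\Theta^5+X_a^5\mathbf 1\{X_b>\Theta\}$, and fewer than $\eps n$ vertices $b$ have $X_b>\Theta$. Exactly one of $a,b$ is pinned with probability $O(\Lambda^2/n)$. Both are pinned with probability $O(\Lambda^4/n^2)=o(\beta^{-5})$. Hence, for large $n$,
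\begin{equation}\label{e:xi}
\E\xi(\pi',a,b)^5\le S:=C_1+1+2\eps\,\fm_{j+1}.
\end{equation}

Now consider $X_v(G_j,\pi)$. By symmetry we may take $v=n-j$. Let $\Delta'$ be the degree of $v$ in $G_j$, and let $y_1,\dots,y_{\Delta'}$ be its edges with $v$ removed. Given $\Delta'$, these are independent uniform $(k-1)$-sets, independent of $G_{j+1}$. For $s=\pm1$ we have
$$\mu^\pi_{G_j,\beta}(\sigma_v=s)=\frac{\Xi_s}{\Xi_1+\Xi_{-1}}\ge\frac{\Xi_s}2,\qquad\Xi_s=\mu^\pi_{G_{j+1},\beta}\Big(e^{-\beta\,\#\{l:\ \sigma\equiv s\text{ on }y_l\}}\Big).$$

Since $k\ge3$, we can choose a random pair $a_l\ne b_l$ from each $y_l$. Starting from $\pi_0=\pi$, process $l=1,\dots,\Delta'$ in turn and set $\xi^s_l=\xi(\pi_{l-1},a_l,b_l)$. If $a_l$ and $b_l$ are both pinned, let $\pi_l=\pi_{l-1}$. Otherwise obtain $\pi_l$ by pinning a vertex that attains the minimum to the colour $-s$. In the first case the $l$th edge costs a factor of at worst $e^{-\beta}$. In the second case it costs nothing, and the new pin has conditional probability at least $e^{-\xi^s_l}$. Therefore $\Xi_s\ge\exp(-\sum_l\xi^s_l)$, and
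$$X_v^5\le\sum_{s=\pm1}(\Delta'+1)^4\Big(1+\sum_l(\xi_l^s)^5\Big).$$

The pinning $\pi_{l-1}$ depends on $G_{j+1}$. However, it belongs to a list of at most $2^{l-1}$ pinnings that is determined by $\pi$, $s$ and the earlier pairs. Summing \eqref{e:xi} over this list gives $\E[(\xi^s_l)^5\mid\Delta']\le2^{l-1}S$ on $\{\Delta'\le\Lambda\}$. The event $\{\Delta'>\Lambda\}$ contributes $o(1)$ to $\E X_v^5$, because $X_v\le\ln2+\beta\Delta'$. Hence
$$\fm_j\le C_0S+1=C_0(C_1+1)+1+\tfrac12\fm_{j+1}.$$
Since $\fm_\Lambda=O(n^{5/3})=o(2^\Lambda)$, iterating gives $\fm_0\le C_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:crit}]
By Lemma~\ref{L:rec}, \eqref{e:viol} and \eqref{e:beta1}, we have $\E F_{\beta^*_n}(G)\ge\E F_{\beta_0}(G)-\eta n/2$ for large $n$. As $\E F_\beta(G)$ is continuous in $\beta$, the maximality of $\beta_n^*$ forces $\beta_n^*=2n^{1/3}$. So Lemma~\ref{L:rec} shows that $d$ is tame.
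\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tame}]
(1) Apply Proposition~\ref{P:crit} with $J=[d/2,2d]$, $d_0=d$, $\beta_0=\beta_1$ and $A$ from Lemma~\ref{L:slope}. That lemma provides a suitable scheme with constant $\beta_n=\beta_0$, and such a scheme is regular by Proposition~\ref{P:limit}.

(2) Suppose that there are $A$ and densities $d_0<d^*$ arbitrarily close to $d^*$ with $\liminf_n\E[-\nabla F_{n^{1/3}}(G(n,d_0))]\le A$. Take $\eta,\beta_1$ from Proposition~\ref{P:crit} for $J=[d^*/2,2d^*]$. By (1) and Lemma~\ref{L:soft} we have $\phi_\beta\ge0$ on $(0,d^*)$. So $\phi(d^*)\ge0$, by the continuity of each $\phi_\beta$. Choose $\beta_0\ge\beta_1$ with $\phi_{\beta_0}(d^*)\le\phi(d^*)+\eta/2$, and take the corresponding $\delta$.

For $d_0$ close to $d^*$ we have $\phi_{\beta_0}(d_0)\le\phi(d^*)+\eta\le\phi(d_0)+\eta$. By Lemma~\ref{L:soft}, the scheme at $d_0$ with $\beta_n=n^{1/3}$ is then $(\beta_0,\eta)$-regular. If in addition $d^*-d_0<\delta$, then some $d>d^*$ is tame. Lemma~\ref{L:soft} gives $\phi(d)\ge0$, which contradicts the definition of $d^*$.
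\end{proof}

\section{The variance calculation}\label{S:clt}

In this section $d$ is tame, no vertex is pinned, $\beta=\beta_n\to\infty$ and $F=F_\beta$. A sequence of functions $Y=Y_n$ of $G$ is \emph{stable} if it is uniformly bounded and $\cI(Y)=O(1)$.

\subsection{The effect of a gadget}
An invariant function $Y$ of hypergraphs on $n$ vertices extends to larger hypergraphs: let $Y(H)$ be the average of $Y$ over the induced subhypergraphs of $H$ with $n$ vertices.

\begin{lemma}\label{L:stab}
If $Y$ is stable and invariant, then $\E|Y(G\oplus T)-Y(G)|\to0$ for every gadget $T$.
\end{lemma}
\begin{proof}
Let $T$ have $i\ge1$ inner vertices and $\kappa$ components. Let $G^+$ be the Poisson hypergraph on $[n+i]$ with the same $\lambda$, and let $I,I'$ be sets of $i$ vertices. Only a fraction $O(1/n)$ of the $k$-sets meet $I'$, and $\E(\nabla_eY)^2$ does not depend on $e$. So by Fact~\ref{F:poi}(2), $Y(G^+-I)$ is within $O(n^{-1/2})$ in $L^2$ of its conditional expectation given $G^+-(I\cup I')$. The same holds for $Y(G^+-I')$, and by invariance the two conditional expectations coincide. Averaging over $I$ and $I'$ gives $\E|Y(G^+)-Y(G^+-w)|=O(n^{-1/2})$ for every vertex $w$.

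Fix an inner vertex $v$ of $T$. In any hypergraph on $n+i$ vertices, $O(n^{\kappa-1})$ copies of $T$ map $v$ to a given vertex $w$. Summing over copies as in the proof of Proposition~\ref{P:tilt}, we get
$$\E|Y(G\oplus T)-Y((G\oplus T)-v)|\le\frac{O(n^{\kappa-1})}{\E N_T(G^+)}\sum_w\E|Y(G^+)-Y(G^+-w)|\to0.$$
Now $(G\oplus T)-v$ has the form $G\oplus T'$ for a gadget $T'$ with $i-1$ inner vertices. The lemma follows by induction on $i$.
\end{proof}

\begin{lemma}\label{L:aT}
For every gadget $T$ there is a number $a_T$, depending only on $T$ and $d$, such that
$$\E\big[Y(G)\big(F(G\oplus T)-F(G)-a_T\big)\big]\to0$$
for every stable invariant $Y$, whenever $\beta_n\le2n^{1/3}$.
\end{lemma}
\begin{proof}
We have $F(G\oplus T)-F(G)=\ln\nu(\psi_{T,\beta})$. Let $\nu_{\min}=\min_\tau\nu(\tau)$. Pinning the terminals one at a time and using tameness shows that $\limsup\E\ln^2\nu_{\min}$ is bounded by a constant that depends only on $r$ and $d$. The numbers $\nu(\psi_{T,\beta})$ and $\nu(Q_z\psi_T)$ both lie in $[\nu_{\min},2^i]$, and they differ by at most $2^i(e^{-\beta}+r(1-z))$. So for any $\zeta>0$ there is $z<1$ with
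$$\limsup\E|\ln\nu(\psi_{T,\beta})-\ln\nu(Q_z\psi_T)|\le\zeta.$$
By Lemma~\ref{L:dense}(2) there is a test function $\Phi$ within $\zeta$ of $\ln\nu(Q_z\psi_T)$. Take $\eta,\beta_1$ from Proposition~\ref{P:tilt}, and choose $\beta_0\ge\beta_1$ with $\phi_{\beta_0}(d)\le\phi(d)+\eta$. By Lemma~\ref{L:soft} our scheme is $(\beta_0,\eta)$-regular. Put $a^\zeta=\bar\Phi(d,\beta_0)$; this number does not depend on the scheme. For $0\le Y\le1$, Proposition~\ref{P:tilt} and Lemma~\ref{L:stab} give
$$\limsup\big|\E[Y(G)(\ln\nu(\psi_{T,\beta})-a^\zeta)]\big|\le3\zeta.$$
The case $Y=1$ shows that $a^\zeta$ has a limit $a_T$ as $\zeta\to0$. The lemma follows for $0\le Y\le1$, and for all stable invariant $Y$ by linearity.
\end{proof}

\subsection{The effect of an edge}
From now on $\beta_n\le n^{1/3}$. Let $V_R$ be the set of vertices at distance at most $R$ from $e_0$ in $G$, with $V_{-1}=\emptyset$. Let $\cN_R$ be the rooted hypergraph on $V_R$ formed by the edges that meet $V_{R-1}$, and let $O_R=G-V_R$. Let $\mathcal A_R$ be the family of $k$-sets that meet $V_R$ but not $V_{R-1}$. Given $\cN_R$, the multiplicities of the $k$-sets in $\mathcal A_R$ and of those avoiding $V_R$ are independent $\Po(\lambda)$ variables. Write $\TT_R$ for the first $R$ generations of $\TT$.

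\begin{lemma}\label{L:g}
There is a square integrable function $g$ of $\TT$ with the following property. Let $g_R=\E[g\mid\TT_R]$. For every $R$, every possible value $b$ of $\TT_R$ and every stable invariant $Y$,
\begin{equation}\label{e:gR}
\E\big[Y(O_R)(\nabla F-g_R(b))\mid\cN_R\cong b\big]\to0.
\end{equation}
\end{lemma}
\begin{proof}
Condition on $\cN_R\cong b$, an event whose probability is bounded below. With probability $1-O(1/n)$, each edge in $\mathcal A_R$ has exactly one vertex in $V_R$, and no two of these edges share a vertex outside $V_R$. Condition on this, and on the numbers of these edges at the vertices of $V_R\setminus V_{R-1}$. These numbers are asymptotically independent $\Po(d)$ variables, and the conditioning does not affect $O_R$.

Then $T=\cN_{R+1}$ is a fixed gadget with inner vertices $V_R$, and so is $T+e_0$. Moreover, $(G,G+e_0)$ is distributed as $(O_R\oplus T,O_R\oplus(T+e_0))$. By Lemma~\ref{L:aT}, under this conditioning $\E[Y(O_R)(\nabla F-a_{T+e_0}+a_T)]\to0$. Since $\nabla F$ is bounded in $L^5$, we may sum over $T$, and the sum converges absolutely by Fatou's lemma. This gives \eqref{e:gR} with
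$$g_R(b):=\E[a_{\TT_{R+1}+e_0}-a_{\TT_{R+1}}\mid\TT_R\cong b].$$
Taking $Y=1$ shows that $g_R(b)=\lim\E[\nabla F\mid\cN_R\cong b]$. By uniform integrability $(g_R(\TT_R))_R$ is a martingale, and $\E g_R^2\le\liminf\E(\nabla F)^2$ by Fatou's lemma. Let $g$ be its limit in $L^2$.
\end{proof}

We write $\|\cdot\|$ for the $L^2$ norm, on $\TT$ in the case of $g-u$ and on $G$ otherwise. The next lemma says that, when tested against stable functions, $\nabla F$ behaves like $g$.

\begin{lemma}\label{L:weak}
Let $u$ be a local function. Let $W$ be stable and unchanged by relabelling the vertices outside $e_0$. Then
$$\limsup|\E[(\nabla F-u)W]|\le\|g-u\|\cdot\limsup\|W\|.$$
\end{lemma}
\begin{proof}
Suppose that $\cI(W)\le K$, and put $W_R=\E[W\mid\cN_R,O_R]$. The families $\mathcal A_R$ are pairwise disjoint. So Fact~\ref{F:poi}(2), applied conditionally on $\cN_R$, gives $\sum_R\|W-W_R\|^2\le K$. Let $R_0$ be so large that $u$ is a function of $\cN_{R_0}$. For each $n$, some $R\in[R_0,2R_0)$ satisfies $\|W-W_R\|^2\le K/R_0$. Passing to subsequences, we may assume that $R$ does not depend on $n$.

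By symmetry, on the event $\{\cN_R\cong b\}$ we have $W_R=Y_b(O_R)$ for a bounded invariant function $Y_b$. By Jensen's inequality $\cI(Y_b)\le K/\pr[\cN_R\cong b]=O(1)$. So \eqref{e:gR} applies to $Y_b$. For any finite set $\mathcal B$ of values of $\TT_R$ we obtain
$$\big|\E[(\nabla F-u)W_R\mathbf 1\{\cN_R\in\mathcal B\}]\big|=\big|\E[(g_R-u)W_R\mathbf 1\{\cN_R\in\mathcal B\}]\big|+o(1)\le\|g-u\|\,\|W\|+o(1).$$
Since $\nabla F$ is bounded in $L^2$, the event $\{\cN_R\notin\mathcal B\}$ contributes arbitrarily little when $\mathcal B$ is large. Replacing $W_R$ by $W$ costs $O(R_0^{-1/2})$. Let $R_0\to\infty$.
\end{proof}

\begin{corollary}\label{C:smooth}
There is a constant $C$ such that $\limsup\|P_s(\nabla F-u)\|^2\le C\|g-u\|$ for every $s<1$ and every local $u$ with $\|g-u\|\le1$.
\end{corollary}
\begin{proof}
Let $\Xi=\nabla F-u$, so that $\limsup\|\Xi\|\le C$ for a constant $C$ independent of $u$. Let $\Xi_L$ be its truncation to $[-L,L]$. The fifth moment bound gives $\|\Xi-\Xi_L\|=O(1/L)$. By Fact~\ref{F:poi}(4), $W=P_{s^2}\Xi_L$ is stable, and
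$$\|P_s\Xi\|^2=\E[\Xi\,P_{s^2}\Xi]=\E[\Xi W]+O(1/L).$$
Apply Lemma~\ref{L:weak} and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:clt}]
Part (1) follows from \eqref{e:gR} with $Y=1$ and uniform integrability.

For (2), fix $c\in\mathbb R$ and let $S=(F+cM-\E[F+cM])/\sqrt n$. Then $\nabla S=(\nabla F+c)/\sqrt n$ and $\E S^2\le\cI(S)=O(1)$. Let $\varphi(y)$ be $\sin(\xi y)$ or $\cos(\xi y)$, where $\xi\in\mathbb R$. Fact~\ref{F:poi}(3), Taylor's formula and the bound $\E|\nabla F|^3=O(1)$ give
\begin{equation}\label{e:stein}
\E[S\varphi(S)]=\frac dk\int_0^1\E\big[\varphi'(S)(\nabla F+c)P_s(\nabla F+c)\big]\,ds+o(1).
\end{equation}

Fix $s<1$ and a local function $u$ with $\|g-u\|\le1$. By Corollary~\ref{C:smooth}, we may replace $P_s(\nabla F+c)$ by $P_s(u+c)$ in the integrand, with an error of $O(\|g-u\|^{1/2})+o(1)$. The function $W=\varphi'(S)P_s(u+c)$ is a product of two stable functions, and hence stable. So by Lemma~\ref{L:weak} we may also replace the remaining factor $\nabla F+c$ by $u+c$. This leaves
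$$\E\big[\varphi'(S)(u(G)+c)(u(G^s)+c)\big].$$
Since $S$ is invariant, we may average over the roots. By \eqref{e:lln} the expression equals $\E\varphi'(S)\cdot\E[(u(\TT)+c)(u(\TT^s)+c)]+o(1)$.

Local functions are dense in $L^2(\TT)$, so we can let $u\to g$. Dominated convergence in \eqref{e:stein} then yields
$$\E[S\varphi(S)]=v\,\E\varphi'(S)+o(1),\qquad v=\varsigma(d)^2+\frac dk(\bar g+c)^2.$$
Hence the characteristic function $f$ of any subsequential limit of $S$ satisfies $f'(\xi)=-v\xi f(\xi)$, and so $S\to N(0,v)$. As $c$ is arbitrary and $M$ is itself asymptotically normal, (2) follows by the Cram\'er--Wold device.

For (3), let $u$ be local. Then $\Cov(u(\TT),u(\TT^s))=\lim\Cov(u,P_su)\ge0$ by Fact~\ref{F:poi}(4), and this covariance tends to $\Var\,u$ as $s\to1$. Both properties pass to $g$ by approximation in $L^2$. So the integral in \eqref{e:var} is non-negative, and it vanishes exactly if $\Var\,g=0$.
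\end{proof}

\end{document}
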